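\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\sfc}{{\mathsf c}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\title{No return for noncompact singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

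\begin{document}

\begin{abstract}
Colding and Minicozzi proved that a smooth mean curvature flow that leaves a neighborhood of a closed shrinker cannot come back to any translated, rotated or dilated copy of it. We prove this for every embedded shrinker in $\RR^3$ of finite topology, including those with cylindrical ends, and for asymptotically conical shrinkers of any dimension and codimension. The flow may pass through singularities.

For the flow of a closed embedded surface in $\RR^3$, we deduce that the rescaled flows about all of its points in space-time have uniformly bounded length, and that the Gaussian density takes only finitely many values.
\end{abstract}

\maketitle

\section{Introduction}

Near a singular point, a mean curvature flow (MCF) is modeled on a shrinker, that is, on a submanifold $\Sigma^n\subset\RR^{n+k}$ with $\vec H+x^\perp/2=0$. Shrinkers are the critical points of the Gaussian area
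\begin{equation}
F(M)=\int_M\varrho\,,\qquad \varrho=\e^{-|x|^2/4}\,,
\end{equation}
and thus the fixed points of its negative gradient flow, the rescaled MCF. Can a flow line escape from one of these fixed points and later come near it again, perhaps at another place and on another scale? Colding and Minicozzi, \cite{CM4}, showed that it cannot when $\Sigma$ is closed and the flow stays smooth. We remove both restrictions for the following class.

\begin{Def}
A smooth properly embedded shrinker has \emph{standard ends} if, outside a compact set, it is a finite (possibly empty) union of ends $E$ of the following two kinds, with pairwise disjoint links.
\begin{itemize}
\item A \emph{conical end}: as $r\to\infty$, $r^{-1}E$ converges smoothly on compact subsets of $\RR^{n+k}\setminus\{0\}$ to the cone over a closed embedded link.
\item A \emph{neck}, allowed for surfaces in $\RR^3$: for a unit vector $v$, which we call its link, $E-rv$ converges smoothly on compact sets to the cylinder of radius $\sqrt2$ about $\RR v$.
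\end{itemize}
\end{Def}

Every shrinker that is a blow-up of the flow of a closed embedded surface in $\RR^3$ has standard ends, by theorem 1.10 of Bamler and Kleiner, \cite{BK}. So does every properly embedded shrinker in $\RR^3$ of finite topology, by theorem 1.1 of Wang, \cite{Wa}, and Lemma \ref{l:disjoint} below. Ilmanen conjectured that only the cylinder has a neck. We do not assume this.

A \emph{flow} will mean a unit-regular\footnote{This means that the flow is smooth near each point of Gaussian density one. Smooth flows, flows obtained by elliptic regularization, and limits of these are unit-regular.} integral Brakke flow of finite entropy. The entropy $\lambda(M)$ is the supremum of $F$ over the orbit of $M$ under the group $\cH$ generated by rigid motions and dilations. It does not increase along a flow, and $\lambda(\Sigma)=F(\Sigma)$ for a shrinker, \cite{CM1}. For measures $M$, $M'$, set
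\[
d(M,M')=\sup\Big\{\Big|\int_M\phi\,\varrho-\int_{M'}\phi\,\varrho\,\Big|\ :\ 0\le\phi\le1,\ |\nabla\phi|\le1\Big\}\,,
\]
and let $\cU_\delta$ be the set of $M$ with $d(M,\Sigma)<\delta$ and $\lambda(M)<\lambda(\Sigma)+\delta$. The entropy condition keeps a distant copy of $\Sigma$ from being part of $M$.

Our main result is that there is no return:

\begin{Thm}\label{t:main}
Let $\Sigma$ be a shrinker with standard ends. There exist $C$ and $\beta>0$ so that, for every small $\delta>0$, a MCF or rescaled MCF that starts in $\cU_\delta$ and leaves $\cH(\cU_{C\delta^\beta})$ never returns to $\cH(\cU_\delta)$.
\end{Thm}

When $\Sigma$ is closed, a small $C^{2,\alpha}$ ball lies in $\cU_\delta$, and local regularity turns closeness in $d$ into smooth closeness a unit of time later. This gives back the no return theorem of \cite{CM4}. Theorem \ref{t:main} follows from an estimate that is independent of the time flowed and works in both time directions:

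\begin{Thm}\label{t:static}
Given $\Sigma$ with standard ends and $\Lambda$, there exist $C$, $\beta>0$ and $\delta>0$ as follows. Let $M_t$, $t\in[t_1,t_2]$, be a rescaled MCF with entropy at most $\Lambda$, and set $D=F(M_{t_1})-F(M_{t_2})$. If $D<\delta$ and $d(M_{t_*},\Sigma)<\delta$ for one time $t_*$, then
\[
d(M_t,M_{t'})\le C\,D^\beta\quad\text{for all }t,t'\in[t_1,t_2]\,.
\]
\end{Thm}

In $\RR^3$ this leads to a statement with no closeness assumption at all:

\begin{Thm}\label{t:global}
Consider the outermost or innermost MCF, through all singularities, of a closed embedded surface in $\RR^3$. Its Gaussian density takes only finitely many values. Moreover, there exists $C$ so that the rescaled flow $M_t$ centered at any point of its space-time support satisfies
\[
\sum_j d(M_j,M_{j+1})\le C\sum_j\big(F(M_j)-F(M_{j+1})\big)^{1/2}\le C^2\,.
\]
In particular, the tangent flow is unique at every point and every time.
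\end{Thm}

\begin{Cor}\label{c:cor}
If one blow-up at a point, or one blow-down, of a flow is a multiplicity one shrinker with standard ends, then it is the only one. The properly embedded shrinkers in $\RR^3$ with genus at most $g$ and entropy at most $\Lambda$ have only finitely many different entropies.
\end{Cor}

Uniqueness of tangent flows was proven by Schulze, \cite{Sc}, for closed shrinkers, following Simon, \cite{S}; by Colding and Minicozzi, \cite{CM3}, for cylinders; and by Chodosh and Schulze, \cite{CS}, and Lee and Zhao, \cite{LZ}, for conical ends. An effective version for cylinders is in \cite{CM5}. The closest earlier work is the preprint \cite{O}, which proves uniqueness for closed surfaces in $\RR^3$, necks included, at the first singular time and with a fixed center.

No return asks for more than uniqueness. The center moves, $F$ can fall below $F(\Sigma)$, and nothing is known about the flow before it comes near $\Sigma$. Our main new tool is Proposition \ref{p:loj}, a Lojasiewicz inequality for weak flows that holds on both sides of $F(\Sigma)$ and involves only two units of time. Its proof alternates improvement and extension, an idea from \cite{CM3}.

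The stationary part of the argument is in the appendices. Its strategy is that of \cite{O}: reduce to a formal power series with one opening parameter for each neck, rule out formal arcs of critical points that open a neck by a Stokes phenomenon for the translator equation, and apply the real Nullstellensatz. We do not claim this strategy, or Proposition \ref{p:arc}, as new. We give a complete proof in the form that we need, organized around a differential equation for moving the place where a neck is cut off. No result of \cite{O} is used.

We do not prove no return for shrinkers of dimension $n\ge3$ with ends that are not conical.

\section{Proof of no return}

From now on, $\Sigma$ has standard ends and flows have entropy at most $\Lambda$. If $M_s$ is a MCF, then $\e^{t/2}M_{-\e^{-t}}$ is a rescaled MCF with velocity $V=\vec H+x^\perp/2$. For a rescaled flow, write $F(t)=F(M_t)$. Brakke's inequality says that, for bounded $\phi\ge0$ with bounded gradient,
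\[
\int_{M_{t_2}}\phi\,\varrho-\int_{M_{t_1}}\phi\,\varrho\le\int_{t_1}^{t_2}\!\!\int_{M_t}\big(\langle\nabla\phi,V\rangle-\phi\,|V|^2\big)\varrho\,.
\]
With $D=F(t_1)-F(t_2)$, taking $\phi=1$ gives $\iint|V|^2\varrho\le D$. Using both $\phi$ and $\sup\phi-\phi$ then gives
\begin{equation}\label{e:move}
\Big|\int_{M_{t_2}}\phi\,\varrho-\int_{M_{t_1}}\phi\,\varrho\,\Big|\le D\sup\phi+\Big(D\iint|\nabla\phi|^2\varrho\Big)^{1/2}\,.
\end{equation}
In particular, $d(M_{t_1},M_{t_2})\le C\sqrt D$ when $t_2-t_1\le2$.

\begin{Pro}\label{p:loj}
There exist $C$, $\delta_1>0$ and $\beta\in(0,\frac14)$ so that if a rescaled MCF has $d(M_t,\Sigma)<\delta_1$ for all $t\in[-1,1]$, then
\[
|F(0)-F(\Sigma)|^{1-\beta}\le C\,\big(F(-1)-F(1)\big)^{1/2}\,.
\]
\end{Pro}

Since $F(\pm1)$ differ from $F(0)$ by at most $F(-1)-F(1)$, the same bound holds for every number between $F(1)$ and $F(-1)$. Let $G_\Sigma(x)=\operatorname{sgn}(x-F(\Sigma))\,|x-F(\Sigma)|^\beta$. Integrating $G_\Sigma'$ between these two values gives
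\begin{equation}\label{e:tele}
\big(F(-1)-F(1)\big)^{1/2}\le C\,\big[G_\Sigma(F(-1))-G_\Sigma(F(1))\big]\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:static}]
Starting from $t_*$, divide time into intervals of length two in each direction. Suppose that \eqref{e:tele} holds on the first $j$ of them in one direction. The right-hand sides telescope and $G_\Sigma$ is $\beta$-H\"older, so \eqref{e:move} shows that the flow moves at most $CD^\beta$ on these intervals. It moves at most $C\sqrt D$ on the next one. If $\delta$ is small, it is therefore within $\delta_1$ of $\Sigma$ there, and \eqref{e:tele} holds again. The theorem follows by induction, since a final shorter interval contributes at most $C\sqrt D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
It is enough to treat MCF. Suppose that the flow starts in $\cU_\delta$ and that some $g\in\cH$ takes a later slice into $\cU_\delta$. Apply $g$ to the whole flow, scaling time accordingly, and translate time so that this slice is at $s=-1$. The associated rescaled flow is defined on an interval $[t_1,0]$, and its slices are images under $\cH$ of the original ones. We have $d(M_0,\Sigma)<\delta$ and
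\[
F(\Sigma)-\delta<F(0)\le F(t_1)\le\lambda(M_{t_1})<F(\Sigma)+\delta\,.
\]
By Theorem \ref{t:static}, every slice is in $\cU_{C\delta^\beta}$. Thus the flow had not left $\cH(\cU_{C\delta^\beta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
We use the following consequence of theorems 1.1, 1.2, 1.7 and 1.10 and lemma 2.13 of \cite{BK}. Take any sequence of centers in the support, times $t_i\to\infty$ and $L_i\to\infty$ so that the drop of $F$ on $[t_i-L_i,t_i+L_i]$ goes to zero. Then a subsequence of the rescaled slices at $t_i$ converges, with multiplicity one, to a shrinker with standard ends.

Cover the set of these limits by countably many balls $\{d(\cdot,\Sigma_i)<\delta_1(\Sigma_i)/2\}$. Call $t$ \emph{$L$-good} for a center if $t\ge L$, the rescaled flow is defined on $[t-L,t+L]$, and $F$ drops by less than $1/L$ there. For some large integer $L$, every $L$-good slice lies in one of the first $L$ balls. Otherwise a sequence of them would converge to a limit outside all of the balls.

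Increasing $L$, Proposition \ref{p:loj} applies on $[t-1,t+1]$ at every good time, for one of finitely many $\Sigma_i$. Thus \eqref{e:tele} holds there with the fixed increasing function $\sum_iG_{\Sigma_i}$, and the sum over the good integer times telescopes. The number of other integer times is bounded independently of the center, by the entropy bound and the finite extinction time. This and \eqref{e:move} give the length bound. Letting $t\to\infty$ in Proposition \ref{p:loj} shows that each density is one of the numbers $F(\Sigma_i)/4\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cor}]
The drop of $F$ on $[t,\infty)$, or on $(-\infty,-t]$, goes to zero as $t\to\infty$, so Theorem \ref{t:static} gives the first claim. The shrinkers in the second claim form a compact set for smooth multiplicity one convergence, \cite{CM2}. They have finitely many ends, \cite{SW}, and hence standard ends. Proposition \ref{p:loj}, applied to static flows, shows that $F$ is locally constant on this set.
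\end{proof}

\section{The proof of Proposition \ref{p:loj}}

We will compare a slice of the flow with a member of a finite dimensional family. Let $\|v\|$ be the Gaussian $W^{1,2}$ norm of a normal field and $Q$ the second derivative of $F$ along normal graphs. On a submanifold where $A$ and $x^\perp$ are bounded, integrating the divergence of $|v|^2\varrho\,x^T$ gives, for compactly supported $v$,
\begin{equation}\label{e:ecker}
\int|x|^2|v|^2\varrho\le C\,\|v\|^2\,.
\end{equation}
Let $m\ge0$ be the number of necks of $\Sigma$. The next proposition is proven in the appendices.

\begin{Pro}\label{p:model}
There are compactly supported smooth normal fields $\chi_1,\dots,\chi_\nu$ on $\Sigma$, an analytic germ $\alpha:(\RR^\nu,0)\to(\RR^m,0)$, and constants $k_0$ and $\beta\in(0,\frac14)$ as follows. If $M$ is the normal graph of $u$ near the supports of the $\chi_i$, set $z_i(M)=\int_\Sigma\langle u,\chi_i\rangle\varrho$.
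\begin{enumerate}
\item On $\Sigma$, we have $c\,\|v\|^2\le Q(v)+C\,|dz(v)|^2$.
\end{enumerate}
For all small $z\in\RR^\nu$ and large $R$ with $R^2|\alpha(z)|\le1$, there are $\sigma\in\RR^\nu$ and a submanifold $\Gamma$ with $\partial\Gamma\subset\{|x|^2=4R\}$ so that:
\begin{enumerate}
\setcounter{enumi}{1}
\item $z(\Gamma)=z$, and the first variation of $F$ at $\Gamma$ is $\sum\sigma_i\,dz_i$. As $z\to0$ and $R\to\infty$, $\sigma\to0$ and $\Gamma\to\Sigma$ smoothly on compact sets.
\item $\Gamma$ has uniformly bounded area ratios. In $B_{\sqrt R}$, it has uniform bounds on $A$ and its derivatives and a tubular neighborhood of uniform size.
\item $|\alpha(z)|^{k_0}+|F(\Gamma)-F(\Sigma)|^{1-2\beta}\le C\,(|\sigma|+\e^{-cR})$.
\end{enumerate}
\end{Pro}

By (2) and (3), $x^\perp$ is bounded on $\Gamma\cap B_{\sqrt R}$. Hence \eqref{e:ecker} holds there and controls the tails uniformly. It follows from local convergence and Rellich's theorem that (1) also holds on $\Gamma$, with uniform constants, for $v$ supported in $B_{\sqrt R}$.

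We will also use that limits of unit-regular flows are unit-regular, and that the convergence is smooth near regular points of the limit; see \cite{Wh} and theorem 4.2 in \cite{ScW}.

\begin{proof}[Proof of Proposition \ref{p:loj}]
Take any $\epsilon>0$ with $F(-1)-F(1)\le\epsilon^2\le2\delta_1$. Choose $t_0\in[-\frac14,\frac14]$ so that $M=M_{t_0}$ has $\int_M|V|^2\varrho\le2\epsilon^2$. When $\delta_1$ is small, $M$ is smoothly close to $\Sigma$ on any given ball. Let $z=z(M)$, $\alpha=\alpha(z)$ and $R=\min\{|\alpha|^{-1/2},\epsilon^{-1}\}$, and take $\Gamma$ from Proposition \ref{p:model}. Since $\e^{-cR}\le\epsilon+o(|\alpha|^{k_0})$, (4) becomes
\begin{equation}\label{e:four}
|\alpha|^{k_0}+|F(\Gamma)-F(\Sigma)|^{1-2\beta}\le C\,(|\sigma|+\epsilon)\,.
\end{equation}
Define $r_*$ by $\e^{-r_*^2/8}=\epsilon$, and fix a small $\omega>0$. For $r\le r_*$, consider the statement
\begin{itemize}
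\item[$(A_r)$] $|\alpha|\le r^{-6}$, and in $B_r$, $M$ is the normal graph over $\Gamma$ of a field $w$ with $C^2$ norm at most $\omega$.
\end{itemize}
This implies that $R\ge r^3$. For any fixed $r_0$, $(A_{r_0})$ holds if $\delta_1$ is small.

\vskip1mm\noindent\emph{Improvement.}
Assume $(A_r)$. Let $\eta$ be a cutoff that is one on $B_{r-2}$ and supported in $B_{r-1}$. Set $v=\eta w$ and $e_r=r^n\e^{-(r-3)^2/8}\ge\epsilon$. Each $z_i$ is the integral of a smooth compactly supported function of position and tangent plane. Since $z(M)=z(\Gamma)$, Taylor expansion gives $|dz(v)|\le C\|v\|^2\le C\omega\|v\|$.

The Gaussian area of a graph over $\Gamma$ has the form $\int G(x,w,\nabla w)\,\varrho$, where the derivatives of $G$ in the last two variables are uniformly bounded, because $A$ and $x^\perp$ are. The first variation at $M$ in the direction $\eta^2w$ is at most $C\epsilon\|v\|$. Expanding it about $\Gamma$ gives
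\[
Q(v)\le C\epsilon\,\|v\|+|\sigma|\,|dz(v)|+C\omega\,\|v\|^2+Ce_r^2\,.
\]
For small $\omega$, (1) now gives $\|v\|\le Ce_r$. Expanding the first variation in $\nu$ fixed compactly supported directions dual to the $dz_i$ gives $|\sigma|\le C(\epsilon+\|v\|)$. Finally, expand $F$ itself, using the area bounds outside $B_{r-3}$. Altogether,
\begin{equation}\label{e:improve}
\|v\|+|\sigma|\le Ce_r\,,\qquad|F(M)-F(\Gamma)|\le Ce_r^2\,.
\end{equation}

\vskip1mm\noindent\emph{Extension.}
We claim that $(A_r)$ implies $(A_{r+1})$ when $r_0\le r\le r_*-1$ and $r_0$ is large. The bound on $\alpha$ follows from \eqref{e:four} and \eqref{e:improve}. Suppose that the graphical statement fails, along a sequence with $r\to\infty$, near points $p$ with $r-1\le|p|\le r+2$.

On unit balls centered in $B_{r-5}$, the unweighted $L^2$ norm of $w$ tends to zero by \eqref{e:improve}. For a test function $\psi\ge0$ on such a ball, apply \eqref{e:move} to $\phi=\psi/\varrho$. Since $\epsilon\le\e^{-r^2/8}$, we get $\int_{M_t}\psi-\int_M\psi\to0$ uniformly in $t\in[-1,1]$. Thus every $M_t$ is weakly asymptotic to $\Gamma$ on these balls.

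Now compare the two mean curvature flows
\[
\sqrt{-s}\,M_{t_0-\log(-s)}-p\quad\text{and}\quad\sqrt{-s}\,\Gamma-p\,,\qquad s\in(-\tfrac32,-\tfrac12)\,.
\]
By (3), the second subconverges to a smooth multiplicity one flow, possibly empty. For each fixed $s<-1$, bounded sets correspond to subsets of $B_{r-5}$ when $r$ is large. Hence the first flow has the same limit for $s<-1$. At $s=-1$, its limit therefore has density one on the smooth limit and zero elsewhere. By unit-regularity, $M-p$ converges smoothly to the limit of $\Gamma-p$. This contradiction proves the claim.

\vskip1mm
By induction, \eqref{e:improve} holds for some $r\in[r_*-1,r_*]$, where $e_r\le C\epsilon^{1-\beta}$. Together with \eqref{e:four}, this gives
\[
|F(0)-F(\Sigma)|\le\epsilon^2+C\epsilon^{2-2\beta}+C\epsilon^{\frac{1-\beta}{1-2\beta}}\le C\epsilon^{\frac1{1-\beta}}\,.
\]
Let $\epsilon^2$ decrease to $F(-1)-F(1)$.
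\end{proof}

\appendix

\section{The finite dimensional reduction}

A Jacobi field can grow quadratically along a neck. Such a field opens the neck into a cone or pinches it off, depending on its sign, and $F$ is not analytic in that direction. We will cut each neck off at a finite place, solve the resulting analytic problem, and study how the solution depends on the cut. Complex surfaces will be complex valued maps on real parameter domains. All geometric formulas are extended to them bilinearly.

\subsection{The constraints}
Let $L$ be the Jacobi operator of $\Sigma$, so $Q(v)=-\int\langle v,Lv\rangle\varrho$, and let $H^1$ be the space with norm $\|\cdot\|$. By \eqref{e:ecker}, $H^1$ embeds compactly in Gaussian $L^2$, and $Q$ is coercive outside a large ball. Thus the Dirichlet problem is solvable and the weak maximum principle holds there. Compactness also gives independent $\chi_i$ for which (1) of Proposition \ref{p:model} holds, and (1) survives adding more of them. By (1), $dz$ is an isomorphism from $\cJ=\{v\in H^1: Lv\in\operatorname{span}\chi_i\}$ to $\RR^\nu$.

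Far out on a neck, $L=\Delta-\frac12\nabla_{x^T}+\frac12+|A|^2$ with $|A|^2\to\frac12$, so $L|x|^{3/2}>0$. The $H^1$ Jacobi field on the far part of the neck with boundary values $|x|^{3/2}$ is therefore at least $|x|^{3/2}$. Cut it off near the boundary to get a field $J$ on $\Sigma$, and add $LJ$ to the span of the $\chi_i$. After doing this for each neck, the subspace $\cJ_0\subset\cJ$ of fields that are $O(|x|)$ has codimension at least $m$. Fix a linear surjection $z\mapsto y\in\RR^{\nu-m}$ that is injective on $\cJ_0$.

\subsection{Conical ends}
On the conical ends, $\sqrt{-s}\,\Sigma$ is a smooth flow on $\{1\le|x|\le2\}\times[-s_0,0]$. For normal fields $v$ and $h$, set $\tilde v=\sqrt{-s}\,v(x/\sqrt{-s})$ and $\tilde h=h(x/\sqrt{-s})/\sqrt{-s}$. Let $\|v\|_{E^2}$ be the parabolic $C^{2,1/2}$ norm of $\tilde v$ plus the $C^{2,1/2}$ norm of $v$ on the rest of $\Sigma$, with the far parts of the necks removed. Define $\|h\|_{E^0}$ in the same way with $\tilde h$ and $C^{0,1/2}$. The shrinker operator for $v$ is the graphical MCF operator for $\tilde v$. It is therefore holomorphic from a ball in $E^2$ to $E^0$, and $F$ is holomorphic on this ball.

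Suppose that $v\in H^1$ and $Lv=h\in E^0$, so $|h|\le C/|x|$. For large $C_0$, far out on these ends,
\[
\big(\Delta-\tfrac12\nabla_{x^T}+\tfrac12+|A|^2\big)\big(|x|-C_0/|x|\big)\le-1/|x|\,.
\]
The maximum principle, applied to $|v|$, gives $|v|\le C|x|$. Interior parabolic Schauder estimates for $\tilde v$ then give, for a fixed compact set $\Omega$,
\begin{equation}\label{e:cone}
\|v\|_{E^2}\le C\,\big(\|h\|_{E^0}+\sup_\Omega|v|\big)\,.
\end{equation}

\subsection{The neck equation}
Rotate a neck so that its link is $(0,0,1)$, and write it as
\[
x=2\sqrt\xi\,\big(\sqrt q\cos\theta,\sqrt q\sin\theta,\sfc\big)\,,\qquad q=\sech^2u(\xi,\theta)\,,\quad\sfc=-\tanh u=\sqrt{1-q}\,.
\]
Thus $\xi=|x|^2/4$, and $(u,\theta)$ are Mercator coordinates on the sphere. Set
\[
N=4\xi^2q\,,\qquad P=Nu_\xi\,,\qquad W^2=1+u_\theta^2+P^2/N\,.
\]
The Gaussian area is $2\iint\e^{-\xi}\sqrt q\,W\,d\xi\,d\theta$. Its Euler--Lagrange equation is
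\begin{align}
\cE(u)&=N(u_{\xi\xi}-u_\xi)+u_{\theta\theta}-1+\cR=0\,,\label{e:neck}\\
\cR&=1-\sfc+\frac{2P}\xi+\frac{\sfc P^2}N\notag\\
&\quad-\frac1{W^2}\Big[P^2u_{\xi\xi}+2Pu_\theta u_{\xi\theta}+u_\theta^2u_{\theta\theta}+\frac{P^3}N\Big(\frac1\xi+\frac{\sfc P}N\Big)+\frac{\sfc P^2u_\theta^2}N\Big]\,.\notag
\end{align}
Below, $P$ and $Nu_{\xi\xi}$ will be bounded and $|N|\le C|\xi|$. Each term of $\cR$ is then either $O(1/N)$ or quadratic in derivatives that involve $\theta$. Without $\cR$ and $u_{\xi\xi}$, the symmetric solutions of \eqref{e:neck} are, to leading order,
\[
q_*=a+\frac1{2\xi}\,,\qquad N_*=4\xi^2q_*=2\xi\,(1+2a\xi)\,.
\]
The cylinder has $a=0$. For $a<0$, the neck pinches at $\xi=-1/(2a)$. The model for the linearization of $\cE$ is
\[
\cL_0=N_*(\partial_\xi^2-\partial_\xi)+\partial_\theta^2+2\,.
\]

For a weight $\fm(\xi)>0$, define norms using Fourier coefficients in $\theta$:
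\begin{gather*}
\|h\|_\fm=\sum_\ell\sup_\xi\frac{|h_\ell|}{\fm}\,,\\
\|v\|_{2,\fm}=\|v\|_\fm+\|v_{\theta\theta}\|_\fm+\|\sqrt{N_*}\,v_{\xi\theta}\|_\fm+\|N_*v_\xi\|_\fm+\|N_*v_{\xi\xi}\|_\fm\,.
\end{gather*}
We write $\one$ for the constant weight. Note that $\|h\,h'\|_\fm\le\|h\|_\one\|h'\|_\fm$.

The difference between a neck of $\Sigma$ and the cylinder has $\|\cdot\|_{2,\one}$ norm tending to zero on $[\xi_0,\infty)$ as $\xi_0\to\infty$. Indeed, smooth convergence at unit scale controls every term except $N_*v_\xi$, together with its $\theta$ derivatives. Equation \eqref{e:neck} controls that term.

\begin{Lem}\label{l:disjoint}
Distinct conical or cylindrical ends of an embedded shrinker in $\RR^3$ have disjoint links.
\end{Lem}

\begin{proof}
Let $v$ lie in both links. If both ends are conical, their flows are smooth near $(v,0)$, disjoint for $s<0$, and touch at $s=0$. This violates the strong maximum principle. If only one is conical, its flow is a smooth sheet within $O(|s|)$ of $v$, and this sheet meets the other end, which is a tube of radius about $\sqrt{-2s}$.

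For two necks, the difference $w>0$ of the graph functions tends to zero and solves a linear elliptic equation $\cL w=0$. Since $\cL$ is asymptotic to $\cL_0$ with $a=0$, we have $\cL1=2+o(1)$ and $\cL\sqrt\xi=(1+o(1))\sqrt\xi$. For small $\epsilon>0$, $w+\epsilon\sqrt\xi$ has an interior minimum on the far part of the neck. At this point $(1+o(1))\,\epsilon\sqrt\xi\ge(2+o(1))(w+\epsilon\sqrt\xi)$, which is impossible.
\end{proof}

\subsection{Complex cuts}
We let $\xi$ run along a path from a large real $\xi_0$ to a \emph{cut} $\tau\in\CC$, with $\partial_\xi$ the derivative along the path. Fix small $b,\kappa>0$ and a small absolute constant $\eta_0$. Constants may depend on $b$ and $\kappa$. Set $\zeta=1+2a\tau$, and let $K$ be large. Let $\cD$ be the set of $(a,\tau)$ with $|\tau|$ large and either
\begin{itemize}
\item[(I)] $\tau>0$, $|a\tau|\le1$ and $\re\zeta\ge b$; or
\item[(II)] $|\arg(-a)|<\eta_0$, $|\zeta|<\eta_0$, $|\arg\zeta|<\frac{2\pi}3$ and $|N_*(\tau)|>K$.
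\end{itemize}
In case (I), the path is $[\xi_0,\tau]$. In case (II), it follows the real axis to $1/(4|a|)$, goes straight to the point where $1+2a\xi=\zeta+2|\zeta|\e^{\frac i2\arg\zeta}$, and goes straight on to $\tau$. We round the corners, smoothly in $(a,\tau)$. With a dot for the arclength derivative, both kinds of path satisfy
\begin{equation}\label{e:adm}
|\arg\dot\xi|\le\tfrac\pi2-c\,,\qquad|\arg(\dot\xi/N_*)|\le\tfrac\pi2-c\,.
\end{equation}
In case (II), this is because, up to $O(\eta_0)$, the middle leg has $\arg\dot\xi=0$ and $|\arg N_*|\le80^\circ$, while the last leg has $\arg\dot\xi=\frac12\arg\zeta$ and $\arg N_*$ between $\frac12\arg\zeta$ and $\arg\zeta$. Along the path, $|\partial_\xi N_*|\le C$ and $|N_*|\ge c\min\{\xi_0,K\}$. Also
\begin{equation}\label{e:qdot}
(\log|q_*|)^{\cdot}=-2\re(\dot\xi/N_*)\,.
\end{equation}
Let $\Pi$ be the projection onto the Fourier modes $|\ell|\le1$.

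\begin{Lem}\label{l:linear}
Consider either
\begin{itemize}
\item[(a)] $\fm=|q_*|^\gamma$ for a fixed $\gamma\in[0,1)$, with $\Pi v(\tau)=0$ and $(1-\Pi)v(\xi_0)=0$; or
\item[(b)] $\fm=|q_*|^{-2}$ or $\fm=|\e^{\xi/3}|$, with $v(\xi_0)=0$.
\end{itemize}
If $\xi_0$ and $K$ are large, then the problem $\cL_0v=h$, $v_\xi(\tau)=\phi$ has a unique solution, and $\|v\|_{2,\fm}\le C(\|h\|_\fm+[\phi])$, where
\[
[\phi]=\fm(\tau)^{-1}\sum_\ell\big(|N_*(\tau)|+|\ell|\,|N_*(\tau)|^{1/2}\big)|\phi_\ell|\,.
\]
\end{Lem}

\begin{proof}
Work with one mode, drop the subscripts, and set
\[
\mu_\pm=\tfrac12\pm\sqrt{\tfrac14+(\ell^2-2)/N}\,.
\]
By \eqref{e:adm}, $|\mu_+|$ and $|\mu_+-\mu_-|$ are comparable to $1+|\ell||N|^{-1/2}$. Also $|N\mu_+\mu_-|=|\ell^2-2|$. The operator $N(\partial_\xi-\mu_+)(\partial_\xi-\mu_-)$ differs from $\cL_0$ by multiplication by $N\partial_\xi\mu_-=O((1+\ell^2)/N)$. This is a small perturbation, so it suffices to treat the product.

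For $|\ell|\ge2$, the arguments of $\dot\xi\mu_+$ and $-\dot\xi\mu_-$ lie between those of $\dot\xi$ and $\dot\xi/N$. For bounded $\ell$, we have $\mu_-=(2-\ell^2)/N+O(N^{-2})$. With $\mu_++\mu_-=1$, \eqref{e:adm} and \eqref{e:qdot}, this gives
\[
\re(\dot\xi\mu_+)-\dot\fm/\fm\ge c|\mu_+|\,,\qquad\pm\big(\re(\dot\xi\mu_-)-\dot\fm/\fm\big)\ge c|\mu_-|\,.
\]
The sign is $+$ for the modes prescribed at $\tau$ and $-$ for those prescribed at $\xi_0$.

Solve $(\partial_\xi-\mu_+)w=h/N$ backwards from $w(\tau)=0$. If $|h|\le\fm$, the first inequality gives $|w|\le C\fm/|N\mu_+|$. Then solve $(\partial_\xi-\mu_-)v=w$ from the end where $v$ is prescribed. The second inequality gives $|v|\le C\fm/(1+\ell^2)$, and hence $|v_\xi|\le C\fm/|N\mu_+|$. The equation bounds $Nv_{\xi\xi}$.

To match the Neumann value, add a multiple of the homogeneous solution with $w(\tau)=1$, which is estimated in the same way. It has $v_\xi(\tau)=1$ if $v$ is prescribed at $\tau$. Otherwise, $v(\tau)=(1+o(1))/(\mu_+-\mu_-)$ as $N\to\infty$, so $v_\xi(\tau)=\mu_+/(\mu_+-\mu_-)+o(1)$. In both cases $v_\xi(\tau)$ is bounded away from zero.
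\end{proof}

\subsection{Solutions with cut necks}
Give the $j$-th neck parameters $(a_j,\tau_j)\in\cD$, always with $|\tau_i|\le2|\tau_j|$ for all $i,j$. Define $u_*$ on each neck by
\[
\sech^2u_*=q_*+\frac{\e^{\xi-\tau}-1}{2\tau^2}\,.
\]
Then $\partial_\xi u_*(\tau)=0$ and $P=\big({-1}+(\xi/\tau)^2\e^{\xi-\tau}\big)/\sfc$. Therefore $N(u_{\xi\xi}-u_\xi)=1+O(1/N_*)$ and $\cE(u_*)=O(1/N_*)$ at $u_*$. Since $\partial N/\partial u=2\sfc N$, the linearization at a nearby $u$ satisfies
\begin{equation}\label{e:pert}
\|(\cE'(u)-\cL_0)v\|_\fm\le C\big(\sup|N_*|^{-1}+\|u-u_*\|_{2,\one}\big)\|v\|_{2,\fm}\,.
\end{equation}
Let $u_{\rm app}$ describe $\Sigma$ away from the necks and for $\xi\le\xi_1$, and equal $u_*$ for $\xi\ge2\xi_1$. In between, interpolate with a cutoff function of $\xi/\xi_1$. Here $\xi_1\gg\xi_0$.

We parametrize nearby surfaces by a field $u$ and vectors $g_j\in\CC^2$. The field gives a normal graph away from the necks and a Mercator graph on them, with an interpolation in between. We then apply $\exp(\psi g_j)$, where $g_j$ is viewed as an infinitesimal rotation about an axis perpendicular to the $j$-th link, and $\psi$ increases from zero to one along that neck. Both transitions take place beyond the supports of the $\chi_i$ and before $\xi_0$. Given $y$, we solve for $(u,g,\sigma)$ in
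\begin{equation}\label{e:problem}
dF=\sum\sigma_i\,dz_i\,,\qquad y(u)=y\,,\qquad u_\xi=0\ \text{ and }\ \Pi(u-u_*)=0\ \text{ at each cut}.
\end{equation}
The first equation is written as the shrinker equation on the conical ends and as \eqref{e:neck} on the necks. By rotation invariance, $g$ enters only on a compact set.

Let $\psi_1$ go from one to zero on $[\xi_0+2,\xi_0+3]$, and let $\psi_2$ go from zero to one on $[\xi_0,\xi_0+1]$. We measure fields by $\|\psi_1v\|_{E^2}+\sum_j\|\psi_2v\|_{2,\fm}$, and right-hand sides by $\|\psi_1h\|_{E^0}+\sum_j\|\psi_2h\|_\fm$. Where one cutoff varies, the other norm controls $v$ in $C^2$ or $C^{2,1/2}$. The commutators with the cutoffs are therefore compact. The equation is quasilinear, so for $\fm=\one$ it is holomorphic and uniformly bounded on a fixed ball about $u_{\rm app}$.

\begin{Lem}\label{l:solve}
Fix $\xi_0$ large and then $\omega$ small. If $K$, $\xi_1$ and the $|\tau_j|$ are large and $y\in\CC^{\nu-m}$ is small, then \eqref{e:problem} has a unique solution within $\omega$ of $(u_{\rm app},0,0)$, for the weight $\one$. At this solution:
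\begin{itemize}
\item[(i)] The linearization of \eqref{e:problem} is invertible.
\item[(ii)] Fix $g$ and use either weight from (b) on each neck. Then a variation $(v,\dot\sigma)$ is uniformly bounded by the linearized equation, $dz(v)$, and the $[v_\xi(\tau_j)]$.
\item[(iii)] On each neck, $\|u_\theta\|_{2,\fm}\le C$ for $\fm=|q_*|^{1-\kappa}$.
\end{itemize}
If all cuts are of type (I), the solution tends to $\Sigma$ and $\sigma\to0$ as $y\to0$ and $\tau_j\to\infty$.
\end{Lem}

\begin{proof}
We first prove uniform estimates for the linear problems in (i) and (ii), at $u_{\rm app}$ or at any solution within $\omega$ of it. Lemma \ref{l:linear}, \eqref{e:pert} and \eqref{e:cone} bound the unknowns by the data, $|\dot g|$, $|\dot\sigma|$, and the supremum of $v$ on a fixed compact set. Suppose that the last three cannot be dropped. Letting $\omega\to0$ and $K,\xi_1,|\tau_j|\to\infty$, a normalized sequence then converges to a nonzero solution of the homogeneous problem on $\Sigma$.

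In case (ii), the limit grows at most like $\e^{\xi/3}$, so it lies in $\cJ$. It has $dz=0$ and hence vanishes. In case (i), the limit $v$ is bounded on the necks. Its sum with the rotation field of $\dot g$ lies in $\cJ_0$ and has $dy=0$, so this sum vanishes. Rotation fields are unbounded on the necks, so $\dot g=0$ and $v=0$. In both cases $\dot\sigma=0$ too, and we have a contradiction.

For real $a_j$ and real paths, the problem in (i) is a Neumann problem of index zero, with $2m+\nu$ additional unknowns and $3m+(\nu-m)$ additional conditions. It is therefore invertible. The method of continuity extends this to all parameters.

The error of $u_{\rm app}$ tends to zero as $K,\xi_1\to\infty$ and $|a_j|\xi_1\to0$, with no condition on $K$ for cuts of type (I). The contraction mapping theorem now gives existence, uniqueness and the last claim. Finally, $u_\theta$ solves the linearized equation on the neck, and both its Neumann value and $\Pi u_\theta$ vanish at the cut. Apply Lemma \ref{l:linear}(a) and \eqref{e:pert} to difference quotients of $u$ in $\theta$, multiplied by a cutoff, to get (iii).
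\end{proof}

Repeating the last step and using the equation shows that the solutions are smooth up to the cuts. They are real for real parameters. By uniqueness, decreasing $b$ or $\kappa$ does not change them. It only requires $y$ to be smaller and $K$ and $|\tau_j|$ to be larger.

\subsection{Moving the cuts}
Let $f$ be the Gaussian area of the solution. Let $q_j$ and $N_j$ be the values of $q_*$ and $N_*$ at $\tau_j$, and set $\epsilon_j=|N_j|^{-1}+|q_j|^{1-\kappa}$.

\begin{Lem}\label{l:cut}
The functions $z$, $\sigma$ and $f$ are holomorphic in $(y,a)$ and in the cuts of type (II), and smooth in the cuts of type (I). For fixed cuts, $(y,a)\mapsto z$ is a local biholomorphism. In the coordinates $(z,\tau)$,
\begin{gather}
df=\sum\sigma_i\,dz_i+\sum4\pi\sqrt{q_j}\,\big(1+O(|q_j|^{1-\kappa})\big)\,\e^{-\tau_j}d\tau_j\,,\label{e:df}\\
\frac{\partial a_j}{\partial\tau_j}=O\big(\epsilon_j|\tau_j|^{-2}\big)\,,\qquad\frac{\partial a_i}{\partial\tau_j}=O\big(|\e^{-\tau_j/4}|\big)\ \text{ for }i\ne j\,.\label{e:da}
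\end{gather}
\end{Lem}

\begin{proof}
Vary the parameters smoothly, with the paths parametrized over fixed intervals, and let a prime denote the variation. By invariance under reparametrization, $v=u'-\xi'u_\xi$ solves the linearization of \eqref{e:problem}. Its data are $y'$, the values $v_\xi(\tau_j)=-\tau_j'u_{\xi\xi}$, and $\Pi v(\tau_j)=(u_*(\tau_j))'$. These are complex linear in $(y',a',\tau')$ and do not otherwise involve the variation of the paths. By (i), $v$, $g'$ and $\sigma'$ are complex linear too.

In the first variation formula for $f$, the boundary term containing $v$ has the factor $u_\xi=0$. The other boundary term is $2\e^{-\tau_j}\tau_j'\int\sqrt q\,W\,d\theta$. With (iii), this gives \eqref{e:df} and the holomorphy.

Let $J$ be $v$ plus the graph variation produced by $g'$. This is the variation with $g$ held fixed, so (ii) applies to it. On a neck, a rotation that tilts the axis contributes $q_*^{-1/2}$ times a first harmonic, with relative error $O(|q_j|^{1-\kappa})$ near the cut. It also preserves the Neumann condition. The modes $\pm1$ of $v(\tau_j)$ vanish. Writing a bar for the average in $\theta$, we get
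\begin{equation}\label{e:gauge}
\frac{q_j'}{2\sfc q_j}=\bar v(\tau_j)=\bar J(\tau_j)+O\big(|q_j|^{1-\kappa}\sup|J(\tau_j)|\big)\,.
\end{equation}
If $z'=0$ and $\tau'=0$, then $J=0$ by (ii), so $a'=0$. Thus $(y,a)\mapsto z$ is a local biholomorphism.

Now fix $z$ and move only $\tau=\tau_j$, with $\tau'=1$. Use the exponential weight on this neck and $|q_*|^{-2}$ on the others. By (iii), $[u_{\xi\xi}(\tau)]\le C|\e^{-\tau/3}|$, so (ii) bounds the norm of $J$ by $C|\e^{-\tau/3}|$. With \eqref{e:gauge}, this gives the second claim in \eqref{e:da}. On the $j$-th neck, integrating $J_\xi$ also gives $|J|\le C|\e^{(\xi-\tau)/3}|/|N_*|$. Divide the linearization of \eqref{e:neck} by $N$, average in $\theta$ and use (iii) to get
\[
|\bar J_{\xi\xi}-\bar J_\xi|\le C\,|N_*|^{-1}\big(|N_*|^{-1}+|q_*|^{1-\kappa}\big)\,|\e^{(\xi-\tau)/3}|\,.
\]
The factor in front of the exponential is at most $C\epsilon_j|N_j|^{-1}(1+|\xi-\tau|)^4$. Integration gives $\bar J(\tau)=\bar J_\xi(\tau)+O(\epsilon_j/N_j)$. At the cut $P=0$, so \eqref{e:neck} gives
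\[
\bar J_\xi(\tau)=-\bar u_{\xi\xi}(\tau)=-\frac{1+O(\epsilon_j)}{N_j}\,.
\]
By \eqref{e:gauge}, $q_j'=-(1+O(\epsilon_j))/(2\tau^2)$. Since $a_j=q_j-1/(2\tau)$, this proves \eqref{e:da}.
\end{proof}

The solutions for (I) and (II) agree where both are defined. Indeed, the paths coincide when $a_j$ is real, and both solutions are holomorphic in $a_j$. We can therefore move the cuts with $z$ fixed, by solving \eqref{e:da}, as long as the parameters stay in $\cD$. Homotopic motions give the same result.

\begin{Lem}\label{l:alpha}
There are $R_0$ and real analytic coordinates $(y,\alpha)$ centered at $z=0$ as follows. If $y$ is small, $R$ is large and $2R|\alpha_j|\le1-\frac32b$ for all $j$, then all of the cuts can be moved from $R_0$ to $R$ with $z$ fixed, and at the end
\begin{equation}\label{e:alpha}
|a-\alpha|\le CR^{-2+\kappa}\,.
\end{equation}
\end{Lem}

\begin{proof}
With all cuts equal to $R$, \eqref{e:da} reads $da/dR=Y(y,a,R)$. Here $Y$ is holomorphic in $(y,a)$ and is $O(R^{-3+\kappa})$ for $|a_j|\le1/(4R)$. On half of this polydisc, Cauchy's estimates bound its first and second $a$ derivatives by $CR^{-2+\kappa}$ and $CR^{-1+\kappa}$. Integrating from infinity gives a solution $a^0(y,R)=O(R^{-2+\kappa})$, and a fundamental matrix $B(y,R)=I+O(R^{-1+\kappa})$ for the linearization along it. Both are holomorphic in $y$.

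Write $a=a^0+B\tilde a$, and define $\alpha$ to be the value of $\tilde a$ at $R_0$. Since $|d\tilde a/dR|\le CR^{-1+\kappa}|\tilde a|^2$, we get $|\tilde a-\alpha|\le CR^\kappa|\alpha|^2$ while $R|\alpha|$ is small. This gives \eqref{e:alpha} in that range, and \eqref{e:da} gives it on the remaining range, where $R$ grows by a bounded factor. If $\kappa$ is later decreased, the same argument applies from a larger starting point, with $\alpha$ unchanged.

Along $a^0(0,R)$, $z$ is constant and the solution tends to $\Sigma$. Thus $(y,\alpha)=0$ corresponds to $z=0$.
\end{proof}

Write $f_R(y,\alpha)$ for $f$ when all cuts are at $R$. By \eqref{e:df}, $|\partial_Rf_R|\le C\e^{-R}$. By Cauchy's estimates, the Taylor coefficients of $f_R$ in $\alpha$ converge as $R\to\infty$. They define a real formal series $\hat f$ in $\alpha$ whose coefficients are analytic in $y$, with $\hat f(0)=F(\Sigma)$. Let $f^{(l)}$ be its truncation at degree $l$ in $\alpha$. For $2R|\alpha_j|\le1-\frac74b$ and each multi-index $I$ with $|I|\le l$,
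\begin{equation}\label{e:taylor}
|\partial^I(f_R-f^{(l)})|\le C_l\,\big(|\alpha|^{l+1-|I|}+\e^{-cR}\big)\,.
\end{equation}
To see this, write $f_R=f_{R_0}+\int\partial_rf_r\,dr$. For $r\le R/8$, the Taylor remainder of $\partial_rf_r$ is at most $C\e^{-r}(r|\alpha|)^{l+1}$. Larger $r$ contribute $O(\e^{-cR})$ to both $f_R$ and $f^{(l)}$. Derivatives cost only powers of $r$.

\section{The Lojasiewicz--Simon inequality}

The series $\hat f$ need not converge. We will show that its critical set lies in $\{\alpha=0\}$, so that a finite truncation is enough. The reason is that cutting a pinching neck on the two sides of the pinch gives two different values of $f$.

\subsection{The translator}
Let a cut go to infinity with $N_j$ bounded. By (iii), the $\theta$ dependence near the cut disappears, as do $q$ and $1/\xi$. Equation \eqref{e:neck} becomes
\begin{equation}\label{e:trans}
N_\xi=2P\,,\qquad P_\xi=1+P+P^2(2+P)/N\,.
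\end{equation}
This is the equation for a rotationally symmetric translator of radius $\sqrt N$.

For $|Z|>K$ and $|\arg Z|<0.6\pi$, take the solution with $(N,P)=(Z,0)$ at $\xi=\tau$. Follow it backwards along the limit of our paths. Then $P+1$ decays exponentially until it is $O(1/N)$, and $P=-1-1/N+O(N^{-2})$ as $N\to\infty$. Thus
\[
\lim\big(\xi+\tfrac12N-\tfrac12\log N\big)=\tau-\Xi(Z)
\]
defines a holomorphic function $\Xi(Z)=-Z/2+O(\log|Z|)$.

The field $J$ in the proof of Lemma \ref{l:cut} converges to a variation of this family with $\tau'=1$. It decays exponentially backwards, so it does not change $\tau-\Xi(Z)$. Therefore, uniformly for $N_j$ in compact sets,
\begin{equation}\label{e:inner}
\partial\tau_j/\partial N_j\to\Xi'(N_j)\,.
\end{equation}
Let $\mathcal C$ be the upward contour made of the rays $\arg Z=\pm0.55\pi$, $|Z|\ge2K$, and the circular arc through $2K$ that joins them.

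\begin{Lem}\label{l:stokes}
The constant $C_*=\int_{\mathcal C}\e^{-\Xi}\sqrt Z\;\Xi'\,dZ$ is not zero.
\end{Lem}

\begin{proof}
As a function of $N$, $\phi=1+1/P$ satisfies
\begin{equation}\label{e:phi}
2\phi_N+\phi=(1-2\phi)/N+2\phi^2-\phi^3\,.
\end{equation}
This can be written as $\phi=(1-2\phi-2N\phi_N)/(N(1-\phi)^2)$. Hence its formal solution $\sum_{j\ge1}c_jN^{-j}$ has $c_j>0$ and $c_{j+1}\ge2(j-1)c_j$, so it diverges; cf.\ \cite{CSS} for this series.

Invert $2\partial_N+1$ by integrating along horizontal lines from $\re N=-\infty$. A contraction argument gives a holomorphic solution $\phi=O(1/N)$ outside the half strip $\{\re N\ge-K,\ |\im N|\le K\}$. Equation \eqref{e:phi} is stable in directions where $\re N$ increases. So $\phi$ continues across the far part of the strip, from above and from below, to solutions $\phi_\pm=O(1/N)$. If these were equal, then $\phi$ would be holomorphic at infinity and the series would converge. Thus the corresponding $P_\pm$ are different.

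The difference $\delta\phi$ of two small solutions satisfies
\begin{equation}\label{e:diff}
(\delta\phi)_N=\big(-\tfrac12+N^{-1}+O(|N|^{-2}+|\delta\phi|)\big)\,\delta\phi\,,
\end{equation}
when one of them is $\phi_\pm$. Hence $\mathcal I(P)=\lim_{N\to+\infty}\e^{N/2}N^{-1}(P-P_+)$ exists, and $\mathcal I(P_-)\ne0$. Let $\mathcal I(Z)$ be its value on the orbit through $(Z,0)$. By \eqref{e:diff}, on the upper ray of $\mathcal C$ we have $|\mathcal I(Z)|\le|Z|^C|\e^{Z/2}|\to0$. In the same way, $\mathcal I(Z)\to\mathcal I(P_-)$ on the lower ray.

The flow \eqref{e:trans} preserves the two-form $\e^{-\xi}N^{-1/2}(1+P^2/N)^{-3/2}\,dN\wedge dP$. Take $\tau=\Xi(Z)$, and evaluate this form on the flow vector and the variation in $Z$. At the cut, the value is $-\e^{-\Xi}Z^{-1/2}$. As $N\to+\infty$, it tends to $-2\mathcal I'(Z)$. Integrating by parts gives
\[
C_*=\tfrac12\int_{\mathcal C}\e^{-\Xi}Z^{-1/2}dZ=\int_{\mathcal C}\mathcal I'\,dZ=-\mathcal I(P_-)\ne0\,.\qedhere
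\]
\end{proof}

\subsection{Critical arcs do not open necks}
We now write $z=(y,\alpha)$. An \emph{arc} is a tuple of real formal power series in $s$ without constant terms.

\begin{Pro}\label{p:arc}
If $\nabla\hat f$ vanishes along an arc $\hat z(s)$, then $\alpha$ vanishes along it.
\end{Pro}

\begin{proof}
Suppose not. Write $\alpha_j=c_js^p+O(s^{p+1})$, and scale $s$ so that $\max|c_j|=\frac12$. Note that $\hat f=F(\Sigma)$ along the arc. We will choose small constants $\eta_2\gg\eta_1$, then $b\ll\eta_1^2$, and $\kappa<1/(2p)$.

\vskip1mm\noindent\emph{Step 1: a better arc.}
Consider the real algebra generated by the coordinates and all derivatives of $\hat f$. Let $\mathfrak p$ be the ideal of elements that vanish along $\hat z$. Choose $h_1,\dots,h_r\in\mathfrak p$ whose gradients along $\hat z$ are a basis, over $\RR((s))$, for the span of the gradients of $\mathfrak p$. Split $z=(z^1,z^2)$ so that $\mathsf D=\det(\partial h/\partial z^1)$ has finite order $e$ along $\hat z$. The derivations
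\[
D_i=\mathsf D\,\big(\partial_{z^2_i}-(\partial h/\partial z^1)^{-1}(\partial h/\partial z^2_i)\cdot\partial_{z^1}\big)
\]
preserve the algebra and kill $h$. By the choice of $h$, they preserve $\mathfrak p$.

Fix $l>2e+p$. Newton's method solves $h(z^1,\hat z^2(s)+s^lw)=0$ for $z^1$ as a formal series in $(s,w)$, equal to $\hat z^1$ at $w=0$. Along this solution, $D_i$ acts as $s^{-l}\mathsf D\,\partial_{w_i}$. By induction on the order in $w$, all of $\mathfrak p$ vanishes along it. Choose $w(s)$ to cancel the terms of $\hat z^2$ of degree greater than $l$. This gives a new critical arc, still called $\hat z$, with the same $p$ and $c_j$ and with $\hat z^2$ a polynomial.

Define $h_R$ by replacing $\hat f$ with $f_R$ in $h$. Consider the annulus $\frac12\le R|s|^p\le1-2b$. By \eqref{e:taylor}, Newton's method there gives a holomorphic solution $z_R(s)=(z^1_R(s),\hat z^2(s))$ of $h_R=0$ for large $R$. It is asymptotic to $\hat z$ to all orders, and $|\partial_Rz_R|\le R^C\e^{-R}$.

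\vskip1mm\noindent\emph{Step 2: exponential smallness.}
We claim that
\begin{equation}\label{e:flat}
|f_R(z_R)-F(\Sigma)|+|\nabla f_R(z_R)|\le R^C\e^{-R}\quad\text{for }0.6\le R|s|^p\le1-3b\,.
\end{equation}
Let $H_R(s)$ be $f_R(z_R)-F(\Sigma)$ or a component of $\nabla f_R(z_R)$, with Laurent coefficients $H_{R,i}$. Since $H_R=O(R^{-l'})$ for every $l'$, each $H_{R,i}\to0$ as $R\to\infty$. For $\rho=\frac12$ and $\rho=1-2b$, Cauchy's estimate gives $|\partial_RH_{R,i}|\le R^C\e^{-R}(R/\rho)^{i/p}$.

The function $r^{i/p}\e^{-r}$ increases up to $r=i/p$ and decreases afterwards. Integrate from $R$ to infinity if $i\le pR$, and from a fixed starting point to $R$ if $i>pR$. In both cases, $|H_{R,i}|\le R^{C'}\e^{-R}(R/\rho)^{i/p}$. Summing the Laurent series gives \eqref{e:flat}.

\vskip1mm\noindent\emph{Step 3: two continuations.}
Set $T=\pm s^{-p}$, with the sign chosen so that $\alpha_j\sim-1/(2T)$ for at least one $j$. Call these necks \emph{pinching}. For large real $T_0$, let $T$ vary in the disc $\Delta=\{|T-T_0|\le\eta_1T_0\}$, and fix a branch of $s$. Set $z=z_{0.9T_0}(s)$. For $0.9T_0\le R\le(1-3b)|T|$, we have $|z-z_R|\le T_0^C\e^{-0.9T_0}$. Taylor expansion at $z_R$ and both parts of \eqref{e:flat} give
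\begin{equation}\label{e:flat2}
|f_R(z)-F(\Sigma)|\le T_0^C\e^{-R}\,.
\end{equation}

Keep $z$ fixed and move the cuts of the other necks along the real axis to $(1+\eta_2)T_0$. These cuts stay of type (I) if $\eta_2$ is small, because either $|c_j|<\frac12$ or $\alpha_j\sim1/(2T)$. Move the pinching cuts to $\tau_\pm=T_0(1+\eta_2\e^{\pm0.45\pi i})$ within the region
\[
\{\,bT_0\le|T-\tau|\le2\eta_2T_0\,,\ |\arg(T-\tau)|\le0.6\pi\,\}\,.
\]
By \eqref{e:da} and \eqref{e:alpha}, these cuts are of type (II). Let $G_\pm(T)$ be the resulting values of $f-F(\Sigma)$. They are holomorphic on $\Delta$.

\vskip1mm\noindent\emph{Step 4: an upper bound.}
For every $T\in\Delta$, we can start from $R=\re T-4bT_0$ and reach the final cuts for $G_+$ while keeping $\re\tau_j\ge R$. If $\im T\le-\eta_1T_0/2$, we can instead start from $R=(1-3b)|T|$ and go straight to $\tau_+$. In this case $|T|-\re T\ge\eta_1^2T_0/10$. By \eqref{e:df} and \eqref{e:flat2}, for large $T_0$ the subharmonic function $\log|G_+|+\re T$ is at most $5bT_0$ on $\partial\Delta$. On a third of $\partial\Delta$ it is at most $(5b-\eta_1^2/10)T_0$. The same holds for $G_-$, using the opposite arc. Since $b\ll\eta_1^2$, Poisson's formula gives
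\begin{equation}\label{e:upper}
|G_\pm(T)|\le\e^{-(1+c)T_0}\quad\text{when }|T-T_0|=o(T_0)\,.
\end{equation}

\vskip1mm\noindent\emph{Step 5: a lower bound.}
Take $T=T_0\exp\big(iT_0^{-1/(2p)}\big)$, so that $\arg T=|s|^{1/2}$. Move the pinching cuts from $\tau_+$ to $\tau_-$ one at a time. By \eqref{e:da},
\[
\partial N_j/\partial\tau_j=-2+O\big(\epsilon_j+|N_j/\tau_j|\big)\,,
\]
so we can use $N_j$ as the parameter and let it follow $\mathcal C$ where $|N_j|\le\eta_2T_0$. The rest of the motion can be done with $\re\tau_j\ge(1+c)T_0$.

Let $X_j$ be the value of $\tau_j$ at which $N_j=2K$, with the other cuts at $0.9T_0$. Moving the other cuts changes this by an exponentially small amount. Along $\mathcal C$, we have $\re(\tau_j-X_j)\ge c|N_j|-C$ and $\sqrt{q_j}=\sqrt{N_j}/(2\tau_j)$. Thus \eqref{e:df}, \eqref{e:inner} and dominated convergence give
\begin{equation}\label{e:jump}
G_--G_+=\frac{2\pi\,\e^{\Xi(2K)}}{T_0}\sum_{j\ \rm pinching}\big(C_*+o(1)\big)\,\e^{-X_j}+O\big(\e^{-(1+c)T_0}\big)\,.
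\end{equation}

It remains to see that the terms cannot cancel. By \eqref{e:da} and \eqref{e:alpha},
\[
X_j=-\frac1{2\alpha_j}+Y_j(z)\,,\qquad|Y_j|\le CT_0^\kappa\,.
\]
This holds for all small $y$, $|\alpha_j+1/(2T_0)|<\eta_1/T_0$, and $|\alpha_i|<0.52/T_0$ for $i\ne j$. On this set, $Y_j$ is holomorphic, and it is real for real $z$. At our point, $|\im y|+T_0|\im\alpha|\le C|s|^{1/2}$. Since $\kappa<1/(2p)$, Cauchy's estimates give
\[
\im Y_j\to0\,,\qquad Y_j=o(|s|^{-1/2})\,.
\]
As the arc is real, $-1/(2\alpha_j)=\mathcal P_j(1/s)+d_j+O(s)$, where $d_j$ is real and $\mathcal P_j$ is a polynomial without constant term.

Suppose that $\mathcal P_i-\mathcal P_j$ has leading term $d\,s^{-l'}$ with $d\ne0$ and $l'\ge1$. The argument of $s$ is a constant minus $|s|^{1/2}/p$. Hence $|\re(\mathcal P_i-\mathcal P_j)|\ge c|s|^{1/2-l'}\ge c|s|^{-1/2}$, and this dominates the $Y$'s. Therefore one group of necks, all with the same polynomial $\mathcal P$, dominates the sum in \eqref{e:jump}. Within this group, each $\e^{-X_j}$ is $\e^{-\mathcal P}$ times a number whose argument tends to zero. Since $C_*\ne0$ and $X_j=T_0+o(T_0)$, we get $|G_--G_+|\ge\e^{-T_0-o(T_0)}$. This contradicts \eqref{e:upper}.
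\end{proof}

\subsection{Proof of Proposition \ref{p:model}}
Let $\Gamma$ be the real solution with the given $z$ and all cuts at $R$. We have already proven (1), and (2) follows from Lemmas \ref{l:solve} and \ref{l:alpha}. The norms bound the area ratios and the curvature of $\Gamma$. Interior estimates for the MCF $\sqrt{-s}\,\Gamma$ on the ends, and elliptic estimates elsewhere, bound the derivatives of curvature. The links stay disjoint under small perturbations, so the tubular neighborhood is uniform. This gives (3).

For (4), we use the formal real Nullstellensatz of Merrien, \cite{M}; see also corollary 4.8 in \cite{AS}. It states that if $h\in\RR[[z]]$ vanishes along every arc along which an ideal vanishes, then the ideal contains $h^{2i}$ plus a sum of squares, for some $i\ge1$. By Proposition \ref{p:arc}, this applies to $h=|\alpha|^2$ and the ideal generated by $\nabla\hat f$. Consequently, along every arc,
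\begin{equation}\label{e:ord}
\operatorname{ord}\nabla\hat f\le4i\operatorname{ord}\alpha\,.
\end{equation}

Set $k_0=4i+1$ and $l=3k_0$. The function $f^{(l)}$ is analytic, and we claim that $|\alpha|^{k_0}\le|\nabla f^{(l)}|$ near $0$. Otherwise, the curve selection lemma gives an analytic arc on which $|\nabla f^{(l)}|<|\alpha|^{k_0}$. Since $\nabla\hat f-\nabla f^{(l)}$ has order at least $l$ in $\alpha$, this contradicts \eqref{e:ord}.

The classical Lojasiewicz inequality gives $\beta\in(0,\frac14)$ so that, near $0$,
\[
|f^{(l)}-F(\Sigma)|^{1-2\beta}\le C\,|\nabla f^{(l)}|\,;
\]
see \cite{BM} for this and for curve selection. By \eqref{e:df}, $|\nabla f_R|\le C|\sigma|$. In \eqref{e:taylor}, the error $|\alpha|^l$ is at most $|\nabla f^{(l)}|^3$ and can be absorbed. Hence $|\nabla f^{(l)}|\le C(|\sigma|+\e^{-cR})$, and
\[
|\alpha|^{k_0}+|f_R-F(\Sigma)|^{1-2\beta}\le C\,\big(|\nabla f^{(l)}|+\e^{-cR}\big)\le C\,\big(|\sigma|+\e^{-cR}\big)\,.
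\]
This is (4). When $m=0$, there are no cuts, $f$ itself is analytic, and (4) is the classical inequality for $f$.\qed

\end{document}
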